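\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\pq}{\pi^{\Q}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{B\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\mult}{\mathrm{mult}}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\dslash}{/\mkern-6mu/}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
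\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Diffeomorphisms of discs and trivial representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Krannich and Randal-Williams' calculation of the rational homotopy groups of $\BDiff_\partial(D^d)$ in degrees up to about $\tfrac32d$. We find these groups by counting trivial representations in the homotopy groups of moduli spaces of manifolds of large genus. The argument is valid in degrees up to about $2d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rational homotopy groups of $\BDiff_\partial(D^d)$}
For $d\neq4$, smoothing theory identifies the classifying space $\BDiff_\partial(D^d)$ with $\Omega^d_0\mathrm{Top}(d)/\mathrm{O}(d)$, so its homotopy groups govern the problem of smoothing families of topological $d$-manifolds. Farrell and Hsiang \cite{FH} determined them rationally in the concordance stable range, in terms of the algebraic $K$-theory of $\Z$. Randal-Williams \cite{RW17} and Krannich \cite{Kr} extended their formula to degrees up to about $d$, where classes discovered by Watanabe \cite{Wat} and Weiss \cite{We21} begin to appear. For even $d$, Kupers and Randal-Williams \cite{KuRW3} reached degrees up to about $2d$. For all $d$, Krannich and Randal-Williams \cite[Theorem A]{KrRW} reached degrees up to about $\tfrac32d$. We give a simpler proof of this last result, in the following stronger form.

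\begin{bigthm}\label{main}
Let $k\ge1$. If $n\ge4$ and $k<4n-4$, then
\[
\pi_k(\BDiff_\partial(D^{2n+1}))\otimes\Q\ \cong\ \big(K_{k+1}(\Z)\otimes\Q\big)\oplus
\begin{cases}\Q&k\ge2n-2,\ k\equiv2n-2\pmod4\\0&\text{otherwise.}\end{cases}
\]
If $n\ge3$ and $k<4n-9$, then
\[
\pi_k(\BDiff_\partial(D^{2n}))\otimes\Q\ \cong\
\begin{cases}\Q&k\ge2n-1,\ k\equiv2n-1\pmod4\\0&\text{otherwise.}\end{cases}
\]
\end{bigthm}

\begin{rem}\label{rem:range}
For $k=1$ and $n\ge3$ both formulas hold, because $\pi_1\BDiff_\partial(D^d)\cong\Theta_{d+1}$ \cite{Cerf} is finite \cite{KeM}, as is $K_2(\Z)$. The ranges in \cite[Theorem A]{KrRW} are $k<3n-7$ and $k<3n-6$. They are empty for $n\le2$, and for $n=3$ the first has $k\le1$. That theorem is therefore recovered in all cases.
\end{rem}

\begin{rem}
In even dimensions our range is that of the complete calculation in \cite{KuRW3}, which we do not use. In odd dimensions the range appears to be new. It ends in the degree $4n-4$ of Watanabe's classes for trivalent graphs with four vertices. We do not treat the refinements in \cite{KrRW} concerning characteristic classes and involutions, nor their applications.
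\end{rem}

\subsection{Structure of the proof of Theorem \ref{main}}
Consider the manifolds
\[V_g=\natural^g(S^n\times D^{n+1}),\qquad W_g=\partial V_g,\qquad W_{g,1}=W_g\setminus\mathrm{int}(D^{2n}).\]
For large $g$, parametrised surgery gives the cohomology of the framed moduli spaces of $V_g$ and $W_{g,1}$, also with coefficients in tensor powers of $\oH_n$ of the manifold. From this we read off enough of their homotopy groups, as representations of mapping class groups. Two observations lead back to the disc.

\begin{enumerate}[label=(\Roman*),leftmargin=0.9cm]
\item The rational homotopy groups of $\BDiff_\partial(V_g)$ are built from \emph{polynomial} representations of $\GL_g$, and the trivial representations among them are exactly those coming from $D^{2n+1}$. In odd dimensions it thus suffices to count trivial representations. The class in degree $2n-2$ arises because, of the three directed trivalent graphs with two vertices, exactly one has a source (Section \ref{sec:odd}).
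\item By multiple disjunction, $\BDiff_\partial(D^{2n})$ is in a range the homotopy limit of a punctured cube of spaces $\BDiff_\partial(W_{h,1})$, all of large genus. This limit discards the parts of their homotopy groups that depend on $h$ (Section \ref{sec:even}).
\end{enumerate}

The substantial inputs are the stable homology theorems of Galatius--Randal-Williams, Botvinnik--Perlmutter and Borel, the descriptions of mapping class groups by Kreck and Wall, and embedding calculus with the estimates of Goodwillie--Klein. The proof in \cite{KrRW} rests on these as well, directly or through the results it cites. That proof then calculates the homotopy Lie algebras and the homology of spaces of self-embeddings, and this is the step we avoid. We therefore need no block diffeomorphisms, no models for homotopy automorphisms, no delooped Weiss fibre sequence, and no calculations for long embeddings or block embeddings of a point. Nor do we need claspers, Watanabe's nontriviality theorem, or computer algebra.

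\subsection{Relation to earlier work}
Studying discs by combining parametrised surgery with embedding calculus is an idea of Weiss \cite{We21}. Handlebodies were brought in by Kupers \cite{Ku} and Krannich \cite{Kr}, and the splitting given by an embedding $V_g\subset D^{2n+1}$ is used in \cite[Section 6]{KrRW}.

Several of our preparatory steps adapt work of Kupers and Randal-Williams. Lemma \ref{lem:calculus} is the argument of \cite{KuRW2}, keeping track of which tensor powers occur. Proposition \ref{prop:twisted} uses a device from \cite{RW18}; its first part is an instance of the results of \cite[Section 3]{KuRW1}, and a case of its second part occurs in \cite[Section 7]{KrRW}. Removing the Borel classes and then passing from cohomology to homotopy is a strategy of \cite{KuRW3}. The outcome, Proposition \ref{prop:YW}, is a variant of calculations made there, with antecedents for surfaces in \cite{Hain,KaM}. Lemma \ref{lem:push} imitates a calculation of Johnson \cite{Jo}. Our contribution consists of the steps (I) and (II), for which we know no earlier source.

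\section{Framed diffeomorphisms and mapping class groups}\label{sec:prelim}
In this section we define the moduli spaces and restrict the representations that can occur in their homotopy groups.

\begin{conv}
We fix $n\ge3$, with $n\ge4$ in statements about diffeomorphisms of $V_g$. (Co)homology is rational unless indicated, and $\pq_k=\pi_k\otimes\Q$. All degrees and all exponents of tensor powers that we need are bounded in terms of $n$ alone. We take $g$ large compared with these bounds, and usually do not mention stable ranges.

We write $H_W=\oH_n(W_g)$, $H_V=\oH_n(V_g)$, and $K=\ker(H_W\to H_V)\cong H_V^\vee$. These spaces are given the parity of $n$, and symmetric and exterior powers $S^p$ and $\Lambda^p$ are formed with the Koszul sign rule. In this sense the intersection form $\lambda$ on $H_W$ is symmetric for all $n$. We drop the subscripts $V$ and $W$ in statements that apply to both.
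\end{conv}

\subsection{The moduli spaces}
By a \emph{framing} of a manifold $M$ of dimension $d\in\{2n,2n+1\}$ we mean a trivialisation of $TM\oplus\R^{2n+1-d}$. The standard embedding $V_g\subset\R^{2n+1}$ gives framings $\ell$ of $V_g$ and $W_{g,1}$. For these manifolds, let $\Fr_\partial(M)\simeq\Map_\partial(M,\SO(2n+1))$ be the space of framings equal to $\ell$ on the boundary, and let $X(M)$ be the component of $\ell$ in the homotopy quotient $\Fr_\partial(M)\dslash\Diff_\partial(M)$. We put
\[X_W=X(W_{g,1}),\qquad X_V=\text{the component of $\ell$ in }\Fr_{D^{2n}}(V_g)\dslash\Diff_{D^{2n}}(V_g),\]
where in $X_V$ only the disc $D^{2n}\subset\partial V_g$ is fixed. Restriction gives a map $X_V\to X_W$, and the base component of its homotopy fibre is $X(V_g)$.

\subsection{Mapping class groups}
Write $\Gamma_V=\pi_1X_V$ and $\Gamma_W=\pi_1X_W$. Let $G_g$ be the automorphism group of $(\oH_n(W_g;\Z),\lambda)$, which is $\mathrm{O}_{g,g}(\Z)$ or $\mathrm{Sp}_{2g}(\Z)$. Reframing in a disc near the boundary gives a homomorphism from $\pi_{2n+1}\SO(2n+1)$ to the centre of $\Gamma_W$.

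\begin{lem}\label{lem:mcg}\
\begin{enumerate}
\item The image of $\Gamma_W\to G_g$ has finite index. Its kernel contains the image of $\pi_{2n+1}\SO(2n+1)$ with finite index.
\item The image of $\Gamma_V\to G_g$ has finite index in the stabiliser of $K$. Its kernel is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$, $\Diff$ and $\Fr$ be the manifold, group and space of framings defining $X$. There is an exact sequence
\[\pi_1\Diff\to\pi_1\Fr\to\Gamma\to\pi_0\Diff\to\pi_0\Fr.\]
We use the following results of Kreck \cite[Theorem 2]{Kreck} for $W_{g,1}$ and of Wall \cite{Wall} for $V_g$ (see \cite[Theorem 3.3]{Kr}). The image of $\pi_0\Diff\to G_g$ has finite index in $G_g$, respectively in the stabiliser of $K$. On its kernel $J$, the derivative along embedded $n$-spheres defines a homomorphism to $\Hom(\oH_n(M;\Z),\pi_n\SO(2n+1))$ with finite kernel and cokernel.

The set $\pi_0\Fr$ maps to the same group with finite fibres, as $\pi_{2n}\SO(2n+1)$ is finite. So $J$ acts on $\pi_0\Fr$ with finite stabilisers and finitely many orbits. Hence the stabiliser of $\ell$ meets $J$ in a finite group, and its image in $(\pi_0\Diff)/J$ has finite index.

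It remains to consider the cokernel of the first map. The group $\pi_1\Fr$, taken modulo $\pi_{2n+1}\SO(2n+1)$ in case (i), embeds in $\Hom(\oH_n(M;\Z),\pi_{n+1}\SO(2n+1))$. View a class in $\pi_{n+1}\SO(n+1)$ as a loop of maps $f_t\colon(D^n,\partial)\to(\SO(n+1),1)$. Then $(x,y)\mapsto(x,f_t(x)y)$ is a loop of diffeomorphisms of any handle $D^n\times D^{n+1}$ of $V_g$, and it changes the framing along the core by the stabilisation of that class. Since $\pi_{n+1}\SO(n+1)\to\pi_{n+1}\SO(2n+1)$ has finite cokernel, these loops span a subgroup of finite index. For $W_{g,1}$ use their restrictions to the boundary, together with the loops obtained by interchanging the factors of each $S^n\times S^n$.
\end{proof}

By (ii), the action on $H_V$ gives an extension
\[1\to U\to\Gamma_V\to L\to1\]
in which $L\le\GL_g(\Z)$ has finite index and $U$ maps with finite kernel onto a lattice in $\Lambda^2K$. In particular $\oH^s(U)=\Lambda^s(\Lambda^2H_V)$.

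\subsection{Admissible modules}
A \emph{tensor module} is an irreducible summand of some $H_W^{\otimes p}$ in the case of $\Gamma_W$, and of some $(H_V\oplus K)^{\otimes p}$ in the case of $\Gamma_V$ or $L$. It is \emph{even} or \emph{odd} according to the parity of $p$. Summands of $H_V^{\otimes p}$ are \emph{polynomial of degree $p$}. By Lemma \ref{lem:mcg}, Borel density and classical invariant theory, the tensor powers above are semisimple. Moreover the invariants of $H_W^{\otimes p}$ have a basis given by the matchings of the factors, and those of $H_V^{\otimes p}\otimes K^{\otimes q}$ by the bijections between the two kinds of factors. Thus parity and degree are well defined.

A module is \emph{admissible} if it has a finite filtration in which each quotient is a direct sum, possibly infinite, of copies of a tensor module. These tensor modules are its \emph{constituents}. We call it even, odd or polynomial if all its constituents are. Admissible modules are closed under subquotients, extensions and tensor products, and restriction along $\Gamma_V\to\Gamma_W$ preserves admissibility and parity.

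In the next two lemmas, $(M,\Gamma,H)$ is $(W_{g,1},\Gamma_W,H_W)$ or $(V_g,\Gamma_V,H_V)$, and $d=\dim M$. The group $\Gamma$ acts on $\pi_k\BDiff_\partial(M)$ by conjugation, fixing the classes supported in a disc.

\begin{lem}\label{lem:calculus}
For $k\ge2$, the cokernel of $\pq_k\BDiff_\partial(D^d)\to\pq_k\BDiff_\partial(M)$ is admissible. Its constituents are summands of $H^{\otimes p}$ with $1\le p\le c$, where $c$ depends only on $k$ and $n$.
\end{lem}

\begin{proof}
Take $D^d\subset M$ to be a half-disc at the fixed part of the boundary, and represent elements of $\Gamma$ by diffeomorphisms fixing a neighbourhood of it. Let $M'$ be the closure of $M\setminus D^d$ and $\partial_0=M'\cap\partial M$. Isotopy extension gives a fibre sequence
\[\Diff_\partial(D^d)\to\Diff_\partial(M)\to\Emb_{\partial_0}(M',M),\]
equivariant for conjugation. So the integral cokernel is a subgroup of $\pi_{k-1}\Emb_{\partial_0}(M',M)$.

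The manifold $M'$ is built from $\partial_0$ by handles of index $d-n\le d-3$. Hence the embedding calculus tower converges, at a rate independent of $g$ \cite{GW,GK}. By \cite[Sections 9--10]{We99}, its $j$th layer is a space of sections over the unordered configuration space of $j$ points in $M'$, prescribed near $\partial_0$ and near the diagonals. The fibre $F_1$ is the frame bundle of $M$. For $j\ge2$ the fibre $F_j$ is the total homotopy fibre of the cube $I\mapsto\Emb(I,M)$, $I\subset\{1,\dots,j\}$, which is simply connected. This description is natural for diffeomorphisms.

Now use the Postnikov tower of $F_j$, and the transfer to the ordered configuration space, which is simply connected. We find that $\pi_{k-1}\Emb_{\partial_0}(M',M)$ has a finite invariant filtration with abelian quotients, which are rationally subquotients of the modules
\[\oH^a_c\big(\Conf_j(M'\setminus\partial_0)\big)\otimes\pq_{a+k-1}(F_j),\]
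with $j\ge1$ and $a$ bounded independently of $g$.

By Poincar\'e duality $\oH_c^*(M'\setminus\partial_0)\cong H$, so $\oH^*_c((M'\setminus\partial_0)^j)\cong H^{\otimes j}$. The complement of $\Conf_j$ in the $j$th power is stratified by copies of $\Conf_i$ with $1\le i<j$. By induction, the first factor is built from summands of $H^{\otimes i}$ with $1\le i\le j$.

By the fibrations which forget a point, the second factor is built from subquotients of the trivial modules $\pq_*\mathrm{O}(d)$ and of $\pq_*(M\setminus P)$, for finite sets $P\subset\mathrm{int}(D^d)$. The space $M\setminus P$ is a wedge of spheres. The associated graded of the lower central series of its homotopy Lie algebra is thus the free Lie algebra on its desuspended reduced homology, which is built from $H$ and trivial modules. So the second factor is built from summands of $H^{\otimes i}$, with $i\ge0$ bounded in terms of the degree and $j$.
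\end{proof}

\begin{lem}\label{lem:framings}
For $k\ge2$, reframing in a disc and forgetting the framing give a complex
\[0\to\pq_{k+d}\SO(2n+1)\to\pq_kX(M)\to\pq_k\BDiff_\partial(M)\to0\]
whose homology modules are sums of copies of $H$. In particular $\pq_kX_W$ and $\pq_kX_V$ are admissible, and $\pq_kX(V_g)$ is admissible and polynomial.
\end{lem}

\begin{proof}
Modulo the image of $\pq_{k+d}\SO(2n+1)$, the module $\pq_k\Fr_\partial(M)$ embeds in $H\otimes\pq_{k+d-n}\SO(2n+1)$. By the long exact sequence of $X(M)\to\BDiff_\partial(M)$, it suffices to show for $k\ge1$ that any $x\in\pi_{k+d}\SO(2n+1)$ which dies in $\pi_kX(M)$ is torsion.

Such an $x$ is the obstruction to extending over one last point a fibrewise framing of an $M$-bundle over $S^{k+1}$ with trivialised boundary. Glue a trivial $M$-bundle to it along the boundary. The resulting closed manifold is stably framed away from a point, with obstruction the image of $x$ in $\pi_{k+d}\SO$. Its signature is zero, since it fibres over a simply connected sphere. By Hirzebruch's theorem its top Pontryagin class vanishes, so $x$ is torsion in $\pi_{k+d}\SO$. Finally, $\pq_*\SO(2n+1)\to\pq_*\SO$ is injective.

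The last assertion follows from Lemma \ref{lem:calculus} and the long exact sequence of $X_V\to X_W$.
\end{proof}

\section{Stable cohomology}\label{sec:stable}
We compute the twisted cohomology of $X_V$ and $X_W$, and then relate it to the homology of certain simply connected spaces $Y_V$ and $Y_W$.

\subsection{Twisted coefficients}
Let $E\to X$ be the universal bundle with fibre $V_g$ or $W_g$. The fixed disc provides a section $X\subset E$. In the case of $W_g$ we write $\int$ for fibre integration and $e$ for the Euler class of the vertical tangent bundle. For a based $2n$-connected space $B$ of finite rational type, let $X^B\to X$ be the bundle with fibre $\Map_*(V_g,B)$ or $\Map_*(W_g,B)$.

\begin{thm}[Galatius--Randal-Williams, Botvinnik--Perlmutter]\label{thm:MW}
The following hold in a range of degrees tending to infinity with $g$.
\begin{enumerate}
\item $\oH^*(X_W^B)$ is the free graded commutative algebra on the classes $\int x$ and $\int ex$, where $x$ runs through a basis of $\widetilde\oH{}^*(B)$.
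\item $\oH^*(X_V^B)\cong\oH^*(\Omega_0^\infty\Sigma^\infty B_+)\cong S^*(\widetilde\oH{}^*(B))$, naturally in $B$.
\end{enumerate}
\end{thm}

Part (i) is \cite[Corollary 1.8]{GRW} for the tangential structure $S^{2n}\times B\to B\mathrm{O}(2n)$ classifying $TS^{2n}$. Part (ii) is \cite[Theorem A*]{BP}, with the stability theorem of \cite{Pe}, for the constant map $B\to B\mathrm{O}(2n+1)$.

For $W_g$, there is a unique class $\epsilon\in\oH^n(E,X_W;H_W)$ restricting on a fibre to the identity of $H_W$. Put
\[\textstyle\kappa_p=\int\epsilon^p\in\oH^{n(p-2)}(X_W;H_W^{\otimes p}),\qquad\kappa'_p=\int e\epsilon^p\in\oH^{np}(X_W;H_W^{\otimes p}).\]
These classes are symmetric in the tensor factors. We fix the sign of $\lambda$ so that it is dual to the invariant tensor $\kappa_2$. A \emph{marked partition} $\sigma$ of $\{1,\dots,p\}$ is a partition into nonempty blocks, some of which are marked, such that unmarked blocks have at least two elements. It defines a class $\kappa_\sigma\in\oH^*(X_W;H_W^{\otimes p})$, the product of $\kappa_{|b|}$ over the unmarked blocks $b$ and of $\kappa'_{|b|}$ over the marked ones.

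\begin{prop}\label{prop:twisted}\
\begin{enumerate}
\item The classes $\kappa_\sigma$ form a basis of $\oH^*(X_W;H_W^{\otimes p})$.
\item $\oH^t(X_V;H_V^{\otimes p})=0$ for $t\neq np$. Moreover $\oH^n(X_V;H_V)\cong\Q$ and $\oH^*(X_V;\Lambda^2H_V)=0$.
\end{enumerate}
In particular $X_V$ and $X_W$ are rationally acyclic in the stable range.
\end{prop}

\begin{proof}
Let $C$ be a finite-dimensional vector space and $m>2n$ even. Take a functorial model for $B=K(C^\vee,m)$, so that $\oH^*(B)=S^*(C)$. In case (ii) put $X'=X_V^B$. In case (i) let $X'$ be the homotopy fibre of the map $X_W^B\to K(C^\vee,m-2n)$ given by the classes $\int c$ for $c\in C$. On cohomology, this deletes these free generators.

In both cases the fibre of $X'\to X$ is an Eilenberg--MacLane space with cohomology $S^*(H\otimes C)$, generated in degree $m-n$. A scalar $z\in\Q^\times\subset\GL(C)$ acts by $z^p$ on the row of the Serre spectral sequence with coefficients $S^p(H\otimes C)$. So the spectral sequence collapses to a $\GL(C)$-equivariant ring isomorphism
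\[\textstyle\oH^*(X')\cong\bigoplus_p\oH^{*-p(m-n)}(X;S^p(H\otimes C)).\]
For $C=\Q^p$, the part of weight $(1,\dots,1)$ on the right is $\oH^*(X;H^{\otimes p})$.

In case (i) the same reasoning applies to the pullback of $E$ to $X'$, compatibly with fibre integration. The tautological class of $c\in C$ corresponds to $\epsilon\otimes c$, as one checks on a fibre. So the monomials of weight $(1,\dots,1)$ in the free generators correspond to the $\kappa_\sigma$.

In case (ii), the part of $S^*(S^{>0}C)$ on which $z$ acts by $z^p$ lies in degree $pm$, which gives $t=np$. For $p=1$ this part is $C$. For $p=2$ it is $S^2C\oplus S^2C$, which does not contain $\Lambda^2C$, whereas $\Lambda^2H\otimes\Lambda^2C$ is a summand of $S^2(H\otimes C)$.
\end{proof}

The following is a case of the contraction formula of \cite{KaM} and \cite[Proposition 3.10]{KuRW1}.

\begin{lem}\label{lem:contraction}
Let $a,b\ge1$. Contracting a factor of $\kappa_{a+1}$ with a factor of $\kappa_{b+1}$ using $\lambda$ gives $\kappa_{a+b}$. Contracting two factors of $\kappa_{a+2}$ gives $\kappa_a'$.
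\end{lem}

\begin{proof}
Let $v\in\oH^{2n}(E)$ be dual to the section and $\Delta\in\oH^{2n}(E\times_XE)$ dual to the diagonal. The section has trivial normal bundle, so $\Delta-v\times1-1\times v$ vanishes on the fibrewise wedge. So does $\lambda(\epsilon\times\epsilon)$. The two classes agree on a fibre, and $W_g\wedge W_g$ is $(2n-1)$-connected, so they are equal. Restricting to the diagonal gives $\lambda(\epsilon^2)=e-2v$. Both claims follow, since $v\epsilon=0$.
\end{proof}

\subsection{Removing the Borel classes}
We use the results of \cite{Bo74} and \cite[Theorem 4.4]{Bo81} in the following form.

\begin{thm}[Borel]
Let $G$ be a subgroup of finite index in $\GL_g(\Z)$ or $G_g$. In a range tending to infinity with $g$, the algebra $\oH^*(G)$ is free graded commutative. It has one generator in each degree $5,9,13,\dots$ in the first case, and one in each positive degree congruent to $2n$ modulo $4$ in the second. The generators are compatible with restriction and with stabilisation in $g$. If $M$ is a nontrivial tensor module of bounded exponent, then $\oH^*(G;M)=0$ in such a range. Finally, $K_{>0}(\Z)\otimes\Q$ is $\Q$ in degrees $5,9,13,\dots$ and zero otherwise.
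\end{thm}

The same description holds for $\Gamma_W$, except that there is no generator of degree $2$. Indeed, for even $n$ the kernel in Lemma \ref{lem:mcg} (i) is finite. For odd $n$ it has a central cyclic subgroup of finite index. The generator of degree $2$ dies in $\oH^2(\Gamma_W)\subset\oH^2(X_W)=0$, so this subgroup is infinite and the Gysin sequence divides out that generator.

Let $\Pi_V$ and $\Pi_W$ be the products of the spaces $K(\Q,i)$ corresponding to the generators of degree $i\le5n$ for $L$ and for $\Gamma_W$ respectively. They are $3$-connected and receive maps from $B\Gamma_V$ and $B\Gamma_W$. Define
\[A=\mathrm{hofib}(B\Gamma\to\Pi).\]
Then $\pi_1A=\Gamma$, and $\Gamma$ acts trivially on $\pi_kA=\pi_{k+1}\Pi$ for $k\ge2$. For $2\le k<5n$ we have
\begin{equation}\label{eq:A}
\pi_kA_V\cong K_{k+1}(\Z)\otimes\Q,\qquad\pi_kA_W\cong\begin{cases}\Q&k\equiv2n-1\pmod4\\0&\text{otherwise.}\end{cases}
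\end{equation}
The former lie in even degrees and the latter in odd degrees. For $\Gamma$-modules $M$ and $N$ we write
\[\Ext^s(M,N)=\oH^s(A;\Hom_\Q(M,N)).\]
Thus $\Ext^0=\Hom_\Gamma$, and there are long exact sequences in both variables.

\begin{lem}\label{lem:ext}
Let $M$ and $N$ be admissible, with $N$ finite-dimensional, and let $0<s\le5n$.
\begin{enumerate}
\item For $\Gamma_W$ we have $\Ext^s(M,N)=0$.
\item For $\Gamma_V$ and a tensor module $M$, the group $\Ext^s(M,N)$ embeds in $\Hom_L(M,\oH^s(U;N))$.
\item $\Ext^s(M,H_V^{\otimes p})=0$ unless $M$ has a polynomial constituent of degree $p+2s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be $\Gamma_W$ or $L$, let $A_G=\mathrm{hofib}(BG\to\Pi)$, and let $P$ be a tensor module. The map $\oH^*(\Pi)\otimes P^G\to\oH^*(G;P)$ is bijective in degrees $\le5n$ and injective in degree $5n+1$. The Serre spectral sequence of $BG\to\Pi$ then gives $\oH^s(A_G;P)=0$ for $0<s\le5n$. This proves (i), by filtering $M$ and $N$ and noting that $\Ext^s(-,N)$ takes sums to products.

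For (ii), use the Serre spectral sequence of $BU\to A_V\to A_L$. The $L$-modules $\oH^b(U;N)$ are admissible, so the columns $1,\dots,5n$ vanish. Part (iii) follows from (ii), because $\oH^s(U;H_V^{\otimes p})=\Lambda^s(\Lambda^2H_V)\otimes H_V^{\otimes p}$.
\end{proof}

As $X$ is rationally acyclic in degrees $\le5n$, the map $X\to B\Gamma$ lifts to $A$, uniquely up to homotopy. Define
\[Y=\mathrm{hofib}(X\to A).\]
This space is simply connected, since $\pi_1X=\pi_1A$ and $\pi_2A=0$. Its rational homotopy groups are admissible by Lemma \ref{lem:framings}. By its Postnikov tower, so are its homology groups. For each $\Gamma$-module $N$ there is a Serre spectral sequence
\begin{equation}\label{eq:ss}
E_2^{s,t}=\Ext^s(\oH_t(Y),N)\ \Longrightarrow\ \oH^{s+t}(X;N).
\end{equation}

\subsection{From homology to homotopy}
For a simply connected space $Y$ there is a natural spectral sequence converging to $\pq_{*+1}Y$ \cite{Qu}. It starts from the free graded Lie algebra on $\widetilde\oH_{*+1}(Y)$, with first differential given by the coproduct. We need two consequences.
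\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} $\pq_kY$ is built from subquotients of $\widetilde\oH_{t_1}(Y)\otimes\dots\otimes\widetilde\oH_{t_j}(Y)$ with $\sum(t_i-1)=k-1$.
\item\label{Q2} If $\widetilde\oH_t(Y)=0$ for $t<n$, then for $k\le3n-3$ there is an exact sequence
\[\oH_{k+1}(Y)\to(S^2\widetilde\oH_*Y)_{k+1}\to\pq_kY\to\oH_k(Y)\to(S^2\widetilde\oH_*Y)_k.\]
The outer maps are coproducts, and for $k=2n-1$ the second map is the Whitehead product.
\end{enumerate}

\section{Even-dimensional discs}\label{sec:even}
We determine the low-degree homotopy groups of $Y_W$, which will also be used in Section \ref{sec:odd}, and then descend to genus zero.

\subsection{The homotopy groups of $Y_W$}
Regard symmetric powers as spaces of symmetric tensors, and put
\[T=S^3H_W,\qquad R(H_W)=S^2(S^2H_W)/S^4H_W.\]
Define $\gamma\colon S^2T\to R(H_W)\oplus\Q$ as follows. The first component contracts one factor of the first copy of $T$ with one factor of the second. The second component contracts all three factors in this way.

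\begin{prop}\label{prop:YW}\
\begin{enumerate}
\item The class $\kappa_3$ induces an isomorphism $\pq_nY_W\cong T$.
\item The Whitehead product $S^2T\to\pq_{2n-1}Y_W$ and $\gamma$ are surjective and have the same kernel. Thus $\pq_{2n-1}Y_W\cong R(H_W)\oplus\Q$.
\item The other groups $\pq_kY_W$ vanish for $k\le3n-3$ and are odd for $k\le4n-4$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H^{[p]}$ be the quotient of $H_W^{\otimes p}$ by all insertions of the tensor $\kappa_2$, and put $M\langle p\rangle=\Hom_\Gamma(M,H^{[p]})$. These functors are exact on admissible modules by Lemma \ref{lem:ext} (i). Together they are faithful, since every tensor module is a summand of some $H^{[p]}$. So they detect exactness.

By \eqref{eq:ss} we have $\oH_t(Y_W)\langle p\rangle=\oH^t(X_W;H^{[p]})$ for $t<5n$. By Proposition \ref{prop:twisted}, this has a basis consisting of the $\kappa_\sigma$ of degree $t$ with no unmarked block of size $2$. The degree of $\kappa_\sigma$ is $jn$ for some $j\equiv p\pmod2$. Hence $\oH_t(Y_W)$ vanishes unless $t=jn$, and then it has the parity of $j$.

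By invariant theory, $T\langle p\rangle$ and $(S^2T)\langle p\rangle$ have bases given by the isomorphism classes of graphs with $p$ numbered legs and one, respectively two, trivalent vertices. The edges record contractions. For one vertex there are two graphs, with $p=3$ and $p=1$. Composition with $\kappa_3\colon\oH_n(Y_W)\to T$ sends them to $\kappa_3$ and $\kappa_1'$, by Lemma \ref{lem:contraction}. These are all the basis elements of degree $n$, which proves (i).

Next we show that
\begin{equation}\label{eq:IH}
0\to\oH_{2n}(Y_W)\to S^2T\xrightarrow{\gamma}R(H_W)\oplus\Q\to0
\end{equation}
is exact, where the first map is the coproduct. After applying $\langle p\rangle$, this map sends a graph to the corresponding contraction of $\kappa_3\cdot\kappa_3$. The disconnected graphs go bijectively to the basis elements with two blocks. The connected graphs have $p=4$, $2$ or $0$, and by Lemma \ref{lem:contraction} they go to $\kappa_4$, to $\kappa_2'$, or into $\oH^{2n}(X_W)=0$ respectively. So the map is surjective. Its kernel is spanned by the differences of connected graphs and, for $p=0$, the theta graph.

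On the other side, $S^2(S^2H_W)\langle p\rangle$ has a basis of graphs with two bivalent vertices, and $(S^4H_W)\langle p\rangle$ is one-dimensional for $p=0,2,4$. So $R(H_W)\langle p\rangle$ is the span of the differences of such graphs. The first component of $\gamma$ adds an edge between the two vertices, which is a bijection onto the connected trivalent graphs. The second component contributes the theta graph. This proves \eqref{eq:IH}.

Part (ii) and the vanishing in (iii) now follow from \ref{Q2}. A tensor product in \ref{Q1} with $\sum t_i=jn$ has the parity of $j$, and it contributes to a degree $k$ with $j(n-1)<k\le jn$. For $3n-2\le k\le4n-4$ this forces $j=3$.
\end{proof}

\subsection{Descent to the disc}
Attach six copies of $W_{g,1}$ to $D^{2n}$ by boundary connected sum. For $S\subset\{1,\dots,6\}$ let $W_S$ be the union of $D^{2n}$ with the copies indexed by $S$, and put $B_S=\BDiff_\partial(W_S)$. This is a cube with $B_\varnothing=\BDiff_\partial(D^{2n})$.

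Goodwillie and Klein \cite[Theorem D]{GK} consider moduli spaces of $d$-manifolds with fixed boundary. They show, for $d>3$, that the $r$-cube given by gluing on $r\ge2$ disjoint pieces, each of handle dimension $q$ relative to its part of the outer boundary, is $(3-d+r(d-q-2))$-cartesian. Our cube consists of the base components of such a cube, with $d=2n$, $q=n$ and $r=6$. Hence
\begin{equation}\label{eq:descent}
\pi_kB_\varnothing\cong\pi_k\holim_{S\neq\varnothing}B_S\qquad\text{for }1\le k<4n-9.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} for $D^{2n}$]
The group $\Gamma=\Gamma_W$ acts on the homotopy groups of the cube and on \eqref{eq:descent}, by conjugating with the same diffeomorphism in all six copies. It acts trivially on $\pi_kB_\varnothing$. For $S\neq\varnothing$ our results apply to $W_S\cong W_{|S|g,1}$, and we write $X_S$, $Y_S$ and $H_S=H_W^{\oplus S}$ for the associated objects. Their admissible modules restrict to admissible $\Gamma$-modules, and parity is preserved. By Lemma \ref{lem:ext} (i) with $N=\Q$, the functor $(-)_\Gamma$ of coinvariants is exact on admissible modules. It kills the odd ones.

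Let $2\le t\le4n-4$. We claim that there are exact sequences, natural in $S\neq\varnothing$,
\begin{gather*}
0\to\pq_{t+2n}\SO(2n+1)\to(\pq_tX_S)_\Gamma\to(\pq_tB_S)_\Gamma\to0,\\
0\to\pq_tY_S\to\pq_tX_S\to\pi_tA_W\to0.
\end{gather*}
The first comes from Lemma \ref{lem:framings}. The second is exact because the higher homotopy groups of $A_W$ are trivial modules in odd degrees, while $\pq_tY_S$ has no trivial constituent for even $t$, by Proposition \ref{prop:YW}. It is natural because Borel's generators are compatible with stabilisation, so that the spaces $X_S$ map compatibly to the same space $\Pi_W$, and the nullhomotopies of these maps are unique.

The class $\kappa_3$, the Whitehead product and $\gamma$ are natural in $S$. So Proposition \ref{prop:YW} gives natural isomorphisms
\[(\pq_tY_S)_\Gamma\cong\begin{cases}R(H_S)_\Gamma\oplus\Q&t=2n-1\\0&\text{otherwise.}\end{cases}\]

The derived limits $\lim^s\Phi$ of a functor $\Phi$ on nonempty subsets are computed by the complex with terms $\prod_{|S|=s+1}\Phi(S)$. A constant functor has its value as limit and has no higher limits. The functor $R(H_S)_\Gamma$ is a natural summand of
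\[\textstyle(H_S^{\otimes4})_\Gamma=\bigoplus_{f\colon\{1,\dots,4\}\to S}(H_W^{\otimes4})_\Gamma.\]
The summand of the complex belonging to $f$ is indexed by the sets $S\supset\mathrm{im}(f)$. It is acyclic, because $\mathrm{im}(f)$ is a nonempty proper subset of $\{1,\dots,6\}$. So all derived limits of $R(H_S)_\Gamma$ vanish. We conclude that $\lim^s(\pq_tB_S)_\Gamma=0$ for $s>0$, and that
\begin{equation}\label{eq:even}
\dim\lim(\pq_tB_S)_\Gamma=\dim\pi_tA_W+\delta_{t,2n-1}-\dim\pq_{t+2n}\SO(2n+1).
\end{equation}

Now let $2\le k\le4n-10$. The Bousfield--Kan spectral sequence $\lim^s\pi_tB_S\Rightarrow\pi_{t-s}\holim B_S$ has columns $0\le s\le5$. The terms of total degree $k$ and the targets of their differentials therefore have $2\le t\le4n-5$. Rationalising and taking coinvariants, we see from \eqref{eq:descent} that $\dim\pq_kB_\varnothing$ is given by \eqref{eq:even} with $t=k$.

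The group $\pq_{k+2n}\SO(2n+1)$ is $\Q$ if $k\equiv2n-1\pmod4$ and $k\le2n-1$, and is zero otherwise. With \eqref{eq:A} this gives the stated formula. The case $k=1$ is Remark \ref{rem:range}.
\end{proof}

\section{Odd-dimensional discs}\label{sec:odd}
In this section $n\ge4$ and all modules are $\Gamma_V$-modules. We write $\mult(M)$ for the multiplicity of the trivial module among the constituents of $M$. The embedding of $V_g$ in a disc splits the map $\BDiff_\partial(D^{2n+1})\to\BDiff_\partial(V_g)$. So Lemmas \ref{lem:calculus} and \ref{lem:framings} give, for $k\ge2$,
\begin{equation}\label{eq:mult}
\mult(\pq_kX(V_g))=\dim\pq_k\BDiff_\partial(D^{2n+1})+\dim\pq_{k+2n+1}\SO(2n+1).
\end{equation}
We compute the left-hand side by comparing $Y_V$ with $Y_W$.

By Lemma \ref{lem:ext} (iii), $A_V$ is rationally acyclic in degrees $\le5n$, so $A_V\to B\Gamma_W$ lifts to $A_W$. By uniqueness of lifts from $X_V$, there is a homotopy commutative square
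\[\begin{tikzcd}X_V\rar\dar&X_W\dar\\A_V\rar&A_W.\end{tikzcd}\]
Fix a homotopy. Let $Z$ be the total homotopy fibre of the square and $F$ the homotopy fibre of its bottom map. Up to path components we have fibre sequences
\begin{equation}\label{eq:Z}
Z\to Y_V\to Y_W\qquad\text{and}\qquad Z\to X(V_g)\to F,
\end{equation}
and $\Gamma_V$ acts on their long exact sequences. The higher homotopy groups of $F$ have only trivial constituents, so $\pq_kZ$ is polynomial for $k\ge2$ by Lemma \ref{lem:framings}. As $\pq_2Y_W=0$, we obtain:
\begin{enumerate}[label=(P)]
\item\label{P} The kernel and cokernel of $\pq_kY_V\to\pq_kY_W$ are polynomial.
\end{enumerate}

\subsection{Trivial constituents in the homology of $Y_V$}
Admissible $\Gamma_V$-modules need not be semisimple, so a trivial constituent need not be a quotient. We detect such constituents by maps to a module of polynomial functions.

\begin{prop}\label{prop:trivial}
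We have $\mult(\oH_t(Y_V))=0$ for $0<t<4n$.
\end{prop}

\begin{proof}
The Lagrangian complements to $K$ in $H_W$ form an affine space over $\Lambda^2K$. The group $\Gamma_V$ acts on it, with $U$ acting by a lattice of translations. Let $O_r$ be the module of polynomial functions of degree $\le r$ on this space, so that $O_r/O_{r-1}=S^r(\Lambda^2H_V)$. Proposition \ref{prop:twisted} (ii), applied to these quotients, gives
\[\oH^t(X_V;O_r)=0\qquad\text{for }0<t<4n.\]

The groups $\oH^*(U;O_r)$ are computed by the Koszul complex of the difference operators for a basis of the lattice. Replacing falling factorials by powers of the coordinates turns this into the de Rham complex of forms with coefficients of degree $\le r$. By the Poincar\'e lemma, $\oH^s(U;O_r)\to\oH^s(U;O_{r+1})$ is zero for $s>0$. Hence $\oH^s(U;O_r)$ is a quotient of
\[\oH^{s-1}(U;O_{r+1}/O_r)=\Lambda^{s-1}(\Lambda^2H_V)\otimes S^{r+1}(\Lambda^2H_V),\]
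which is polynomial of degree greater than $2r$.

Choose $r$, depending only on $n$, such that no $\oH_t(Y_V)$ with $t<4n$ has a polynomial constituent of degree greater than $2r$. By Lemma \ref{lem:ext} (ii), $\Ext^s(-,O_r)$ vanishes for $0<s\le5n$ on all subquotients of these modules. So \eqref{eq:ss} gives
\[\Hom_\Gamma(\oH_t(Y_V),O_r)=\oH^t(X_V;O_r)=0\qquad\text{for }0<t<4n.\]
The functor $\Hom_\Gamma(-,O_r)$ is exact on these subquotients and nonzero on $\Q$, so $\Q$ is not among them.
\end{proof}

\subsection{The homology of $Y_V$ in low degrees}
Let $\mu\colon T\to H_W\to H_V$ be the contraction of two factors followed by the projection. We need one explicit bundle.

\begin{lem}\label{lem:push}
The composition $\pq_nY_V\to\pq_nY_W\cong T\xrightarrow{\mu}H_V$ is nonzero.
\end{lem}

\begin{proof}
The map is given by the class $\mu(\kappa_3)$, so it extends to $\pq_nX_V$. Since $\pi_nA_V$ is a trivial module, it suffices to show that the extension is nonzero.

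Write $V_g=V_{g-1}\natural V_1$ and let the attaching disc of $V_1$ vary. Consider embeddings $D^{2n}\hookrightarrow W_{g-1,1}$ together with a homotopy from the induced framing to the standard one. The space of these fibres over $W_{g-1,1}$, and the fibre $\mathrm{hofib}(\mathrm{O}(2n)\to\mathrm{O}(2n+1))$ is $(2n-2)$-connected. We can therefore move the disc along the sphere $f=S^n\times\{*\}$ in the first summand. This gives a class in $\pi_nX_V$. Let $E\to S^n$ be the associated $W_g$-bundle.

Let $a_i,b_i\in\oH^n(W_g)$ be the standard hyperbolic basis, and choose $x\in\oH^n(V_{g-1})$ with $\langle x,f\rangle=1$. For $y\in\oH^n(W_g)$ let $\epsilon(y)\in\oH^n(E)$ be its extension vanishing on the fixed section. Pairing $\mu(\kappa_3)$ with $x$ gives
\[\textstyle\sum_{i=1}^g\pm2\int_E\epsilon(a_i)\epsilon(b_i)\epsilon(x).\]
For $i<g$ all three classes are pulled back along the map $E\to W_{g-1}$ which collapses the last summand, so their product vanishes. The class $\epsilon(a_g)\epsilon(b_g)$ is dual to a section lying in the moving summand, and $\epsilon(x)$ evaluates on this section to $\langle x,f\rangle$. So the sum is $\pm2$.
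\end{proof}

Put $T_0=\ker(T\to S^3H_V)$. It is odd, with filtration quotients $S^2H_V\otimes K$, $H_V\otimes S^2K$ and $S^3K$. By invariant theory, its only polynomial constituent is a single copy of $H_V$.

\begin{prop}\label{prop:YV}\
\begin{enumerate}
\item $Y_V$ is rationally $(n-1)$-connected, and $\pq_nY_V\to T$ is an isomorphism onto $T_0$.
\item $\oH_t(Y_V)$ vanishes for $n<t\le2n-2$ and is even for $n<t\le3n-3$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $t$, using the following consequence of \eqref{eq:ss} and Lemma \ref{lem:ext} (iii). If no $\oH_{t'}(Y_V)$ with $t'<t$ has a polynomial constituent of degree $p+2s$ with $s>0$, then
\begin{equation}\label{eq:detect}
\Hom_\Gamma(\oH_t(Y_V),H_V^{\otimes p})=\oH^t(X_V;H_V^{\otimes p}).
\end{equation}
By Proposition \ref{prop:twisted}, the right-hand side vanishes unless $t=np$. Note also that a nonzero polynomial module has a nonzero map to some $H_V^{\otimes p}$.

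\smallskip\noindent\emph{The case $2\le t<n$.} Here $\oH_t(Y_V)=\pq_tY_V$ is polynomial by \ref{P} and Proposition \ref{prop:YW}, so it vanishes by \eqref{eq:detect}.

\smallskip\noindent\emph{The case $t=n$.} Write $N=\oH_n(Y_V)=\pq_nY_V$ and $\varphi\colon N\to T$. By \eqref{eq:detect}, $\Hom_\Gamma(N,H_V^{\otimes p})$ is one-dimensional for $p=1$ and zero otherwise. Taking $p=3$ shows that $\varphi(N)\subset T_0$. By Lemma \ref{lem:push}, $\varphi(N)$ has the constituent $H_V$, so $T_0/\varphi(N)$ has no polynomial constituent. This quotient is polynomial by \ref{P}, hence zero. Since $\Ext^1(T_0,H_V^{\otimes p})=0$, we obtain exact sequences
\[0\to\Hom_\Gamma(T_0,H_V^{\otimes p})\to\Hom_\Gamma(N,H_V^{\otimes p})\to\Hom_\Gamma(\ker\varphi,H_V^{\otimes p})\to0.\]
The middle term is zero or spanned by $\mu\varphi$, so the last term vanishes for all $p$. As $\ker\varphi$ is polynomial by \ref{P}, it is zero.

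\smallskip\noindent\emph{The case $n<t\le2n-2$.} Again $\oH_t(Y_V)=\pq_tY_V$ is polynomial, since $\pq_tY_W=0$. The polynomial constituents in lower degrees have degree at most $1$, so \eqref{eq:detect} applies for all $p$ and shows that $\oH_t(Y_V)=0$.

\smallskip\noindent\emph{The case $2n-1\le t\le3n-3$.} The module $(S^2\widetilde\oH_*Y_V)_t$ is zero or $S^2T_0$, so it is even. So is $\pq_tY_W$. By \ref{Q2} and \ref{P}, every odd constituent of $\oH_t(Y_V)$ is therefore polynomial. If there were one, the topmost odd filtration quotient would have a nonzero map to $H_V^{\otimes p}$ with $p$ odd. This map would extend to $\oH_t(Y_V)$, because $\Ext^1(-,H_V^{\otimes p})$ vanishes on even modules. But the only odd polynomial constituent in lower degrees is $H_V$, so \eqref{eq:detect} applies and forces $t=np$. This is impossible for $n<t<3n$.
\end{proof}

\subsection{Counting trivial representations}

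\begin{prop}\label{prop:count}
For $2\le k\le4n-5$ we have $\mult(\pq_kZ)=\delta_{k,2n-2}$.
\end{prop}

\begin{proof}
Let $k\le4n-4$. By Proposition \ref{prop:YV}, the nonzero tensor products contributing to $\pq_kY_V$ in \ref{Q1} are among
\[\oH_k(Y_V),\qquad T_0\otimes T_0,\qquad T_0\otimes\oH_t(Y_V)\ \text{ with }n<t\le3n-3,\qquad T_0^{\otimes3}.\]
The first has no trivial constituent by Proposition \ref{prop:trivial}, and the last two are odd. So $\mult(\pq_kY_V)=0$ unless $k=2n-1$. The same holds for $Y_W$ by Proposition \ref{prop:YW}. In the remaining degree, Whitehead products give a commutative square
\[\begin{tikzcd}
S^2T_0\rar[hook]\dar&S^2T\dar[two heads]\\
\pq_{2n-1}Y_V\rar&\pq_{2n-1}Y_W\cong R(H_W)\oplus\Q.
\end{tikzcd}\]
By \ref{Q2} and Proposition \ref{prop:trivial}, the kernel and cokernel of the left map have no trivial constituent.

To find the multiplicities in the other three corners, we replace $H_W$ by $H_V\oplus K$ and count $L$-invariants. These have bases of directed graphs without legs, each edge running from a factor $H_V$ to a factor $K$.
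\begin{enumerate}
\item For $S^2T$ there are two trivalent vertices. The theta graph has two orientations up to isomorphism and the dumbbell has one, so $\mult(S^2T)=3$.
\item For $S^2T_0$ each vertex must have an incoming edge. This excludes only the theta graph with three parallel edges, so $\mult(S^2T_0)=2$.
\item For $S^2(S^2H_W)$ the graphs are two parallel edges, two opposite edges, and two loops. For $S^4H_W$ there is one graph. So $\mult(R(H_W)\oplus\Q)=3-1+1=3$.
\end{enumerate}
By (i) and (iii), the kernel of the right map has no trivial constituent. Hence neither has the kernel of the bottom map, and its cokernel has multiplicity $3-2=1$. The claim follows from the first sequence in \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $D^{2n+1}$]
By Remark \ref{rem:range} we may assume $2\le k\le4n-5$. By \eqref{eq:A}, the map $A_V\to A_W$ is zero on higher homotopy groups. So the higher homotopy groups of $F$ lie in even degrees, and
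\[\dim\pi_kF=\dim\pi_kA_V+\dim\pi_{k+1}A_W.\]
The trivial constituent of $\pq_*Z$ in Proposition \ref{prop:count} also lies in an even degree, and $\pi_1Z$ is torsion, being a quotient of $\pi_2Y_W$. The relevant connecting maps of the second sequence in \eqref{eq:Z} therefore vanish rationally. Now \eqref{eq:mult} gives
\begin{multline*}
\dim\pq_k\BDiff_\partial(D^{2n+1})=\dim\big(K_{k+1}(\Z)\otimes\Q\big)+\delta_{k,2n-2}\\
+\dim\pi_{k+1}A_W-\dim\pq_{k+2n+1}\SO(2n+1).
\end{multline*}
The last two terms vanish unless $k\equiv2n-2\pmod4$. In that case $\dim\pi_{k+1}A_W=1$, while $\pq_{k+2n+1}\SO(2n+1)$ is $\Q$ for $k\le2n-2$ and zero for $k>2n-2$. This is the stated formula.
\end{proof}

\end{document}
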